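# Brownian motions of operators on $L_p$ are linearizable; those of circle homeomorphisms need not be

Claude

*Autonomous unpublished manuscript*

> Every strongly continuous Brownian motion in the group of all bounded invertible operators on a separable Banach space is generated by countably many independent scalar Brownian motions, provided that the space or its dual has martingale cotype 2. This covers the Hilbert space, $L_p$ and the Schatten classes for $1<p<\infty$; no isometry or norm bound is assumed. The statement fails for reflexive spaces, even for isometries. The counterexample comes from homeomorphisms of the circle, whose Brownian motions generate a continuum of nonisomorphic black noises. This proves a conjecture of Tsirelson.

## Introduction

A Brownian motion in a topological group is a continuous process that starts at the unit and has stationary independent increments $X(t)X(s)^{-1}$. It is called linearizable if, on every time interval, its increments generate the same $\sigma$-field as the increments of some finite or countable family of independent scalar Brownian motions. In a Lie group such a family is supplied by a stochastic differential equation. In a large group there may be no equation to start from.

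Tsirelson [14, Th. 1.6] proved that every Brownian motion in the unitary group of a Hilbert space, with the strong operator topology, is linearizable. His proof uses continuous quantum measurements and depends on the trace. The survey [16, Sect. 8] carries the method over to Hilbert space contractions. He conjectured that linearizability fails in some Polish group [14, 1.11], and left open the case of the homeomorphism group of a manifold. Vershik and Tsilevich [19, Sect. 1.5] also list homeomorphism groups, and the isometry group of the Urysohn space, as unsettled. The familiar nonlinearizable flows coalesce or split [10, 16, 21], so they do not live in groups.

The main result of this paper extends Tsirelson's theorem in two directions at once. Unitary operators are replaced with arbitrary bounded invertible ones. The Hilbert space is replaced with any separable Banach space $E$ such that $E$ or $E^*$ has martingale cotype 2.

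Some geometric assumption is necessary. We construct Brownian motions of circle homeomorphisms whose noise contains no scalar Brownian motion at all. This proves the conjecture and settles the two cases mentioned above. We then realize the same noises by isometries of reflexive spaces.

Sect. 1 states the results and recalls the general facts about noises that we take from [14]. The unitary theorem is not among them; it gets a new proof. Sect. 2 relates the two directions of time for an abstract noise. Sect. 3 applies this to operators. Sect. 4, on the circle, and Sect. 5, on reflexive spaces, do not depend on Sects. 2 and 3.

Several ideas are borrowed. The spaces of Sect. 2 are one-sided relatives of Tsirelson's "first superchaos" (see [20]). Sect. 4 combines periodic homogenization [3] with the noise sensitivity test of [15]. The plan of approaching a black noise by increasingly sensitive white ones goes back to Tsirelson and Vershik [17]. Sect. 5 imitates, for groups, the construction of Davis, Figiel, Johnson and Pełczyński [4], and uses stable metrics as in [2].

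Banach spaces are real; a complex one is treated as real. The group $\mathrm{GL}(E)$ of all bounded invertible operators is in general not a topological group in the strong topology, so we make the definition explicit.

**Definition.** Let $E$ be a separable Banach space. A *Brownian motion in* $\mathrm{GL}(E)$ is a family of strongly measurable random operators $X(t)\in\mathrm{GL}(E)$, $t\ge0$, such that

(a) $X(0)=1$, and the increments $X_{s,t}=X(t)X(s)^{-1}$ are stationary and independent;

(b) almost surely, $t\mapsto X(t)x$ and $t\mapsto X(t)^{-1}x$ are continuous for all $x\in E$.

For example, a strongly continuous representation of a Polish group on $E$ sends Brownian motions in the group to Brownian motions in $\mathrm{GL}(E)$.

## 1. White groups and black noises

A *noise* [14, Def. 1.1] is a family of sub-$\sigma$-fields $\mathcal F_{s,t}$, $s\le t$, of a Lebesgue probability space, together with measure preserving time shifts, such that $\mathcal F_{r,s}$ and $\mathcal F_{s,t}$ are independent and generate $\mathcal F_{r,t}$. We write $\mathcal F_A$ for the $\sigma$-field of a finite union $A$ of intervals. A Brownian motion, extended to negative times, generates a noise through its increments. The *reversed* noise has the $\sigma$-fields $\mathcal F_{-t,-s}$.

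A noise is *predictable* if all martingales $t\mapsto\mathbb E(f|\mathcal F_{s,t})$, $f\in L_2$, have continuous versions. Its *linear part* $\mathcal F^{\rm lin}$ is then the noise generated by all scalar Brownian motions whose increments are adapted to $(\mathcal F_{s,t})$ and compatible with the shifts.

**1.1 Definition.** A predictable noise is *linearizable* if $\mathcal F^{\rm lin}=\mathcal F$. It is *black* if it is nontrivial and $\mathcal F^{\rm lin}$ is trivial. Following [15], a Polish group is *white* if all its Brownian motions generate linearizable noises.

In the terminology of [14], a white group is one that is Brown subordinate to the Hilbert space.

**1.2 Note.** We use the following facts from [14].

(a) For every $r\in\mathbb R$ and $f\in L_2(\mathcal F_{\mathbb R})$, we have $\mathbb E(f|\mathcal F_{\mathbb R\setminus(r-\varepsilon,r+\varepsilon)})\to f$ as $\varepsilon\to0$ [14, 2.1].

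(b) Each such $f$ has a *spectral measure* $\mu_f$ on compact sets $C\subset\mathbb R$, satisfying $\mu_f\{C\subset A\}=\|\mathbb E(f|\mathcal F_A)\|^2$ and $\mu_f\{r\in C\}=0$ for every $r$ [14, 2.3, (2.8)].

(c) The *first chaos* $\hat L_1$ consists of the centered $f$ that belong to $L_2(\mathcal F_{-\infty,r})+L_2(\mathcal F_{r,\infty})$ for every $r$. The orthogonal projection $Q$ onto it satisfies $\|Qf\|^2=\mu_f\{\operatorname{card}C=1\}$ [14, Sect. 2].

(d) For a predictable noise, $f$ is $\mathcal F^{\rm lin}$-measurable if and only if $\mu_f$ is carried by finite sets. The linear part is trivial if and only if $\hat L_1=\{0\}$ [14, 2.11, 2.12].

(e) The noise of a Brownian motion in a Polish group is predictable [14, 1.13].

A Banach space has *martingale cotype* 2 if there is a constant $c$ such that
$$\sum_k\mathbb E\|d_k\|^2\le c\,\mathbb E\Big\|\sum_kd_k\Big\|^2$$
for all finite square integrable martingale difference sequences in it. By Pisier [12], this holds if and only if some equivalent norm has a modulus of convexity of power type 2. In particular, such a space is reflexive.

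**1.3 Theorem.** Let $E$ be a separable Banach space such that $E$ or $E^*$ has martingale cotype 2. Then every Brownian motion in $\mathrm{GL}(E)$ generates a linearizable noise.

The assumption holds for the Hilbert space, for separable $L_p$ and the Schatten classes $S_p$ with $1<p<\infty$ (see [1]), and for their closed subspaces and quotients. The proof is completed in Sect. 3.

**1.4 Corollary.** A Polish group is white if it has an injective strongly continuous representation by bounded operators on such a space.

Indeed, an injective Borel map between standard Borel spaces does not change the $\sigma$-field generated by a random variable (the Lusin–Souslin theorem [8, 15.2]).

**1.5 Theorem.** There is a continuum of Brownian motions in the group of orientation preserving homeomorphisms of the circle whose noises are black and pairwise nonisomorphic.

Thus Conjecture 1.11 of [14] is true. The theorem also confirms the expectation, stated at the end of [14, Sect. 1], that black noises form a continuum.

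**1.6 Corollary.** The homeomorphism group of a compact manifold of positive dimension is not white. Neither is the isometry group of the Urysohn space.

**1.7 Theorem.** The noise of any Brownian motion in a Polish group is also generated by a Brownian motion in the group of linear isometries of some separable reflexive Banach space.

See Sect. 4 for the proofs of 1.5 and 1.6, and Sect. 5 for 1.7. By 1.5 and 1.7, reflexivity cannot replace the assumption of Theorem 1.3. An intermediate case is not decided here.

**1.8 Question.** Is the isometry group of every separable uniformly convex space white?

## 2. Forward and backward spaces of a noise

A *subsystem* $\mathcal G$ of a noise is a family of $\sigma$-fields $\mathcal G_{s,t}\subset\mathcal F_{s,t}$ such that $\mathcal G_{r,t}=\mathcal G_{r,s}\vee\mathcal G_{s,t}$. Shift invariance is not required.

Let $\pi$ be a partition of a bounded interval $I=(s,t)$ into intervals $I_k=(t_{k-1},t_k)$. Then $L_2(\mathcal F_I)=\bigotimes_kL_2(\mathcal F_{I_k})$. Put $N_k=L_2(\mathcal F_{I_k})\ominus L_2(\mathcal G_{I_k})$ and
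$$A_\pi=\bigoplus_kL_2(\mathcal G_{s,t_{k-1}})\otimes N_k\otimes1,\qquad B_\pi=\bigoplus_k1\otimes N_k\otimes L_2(\mathcal G_{t_k,t}).$$
Both spaces are orthogonal to $L_2(\mathcal G_I)$ and decrease when $\pi$ is refined. Their intersections over all $\pi$ are the *forward space* $A(\mathcal G,I)$ and the *backward space* $B(\mathcal G,I)$. Time reversal interchanges the two. Intersecting over the refinements of a fixed $\pi$ gives
$$\begin{aligned}A(\mathcal G,I)&=\bigoplus_kL_2(\mathcal G_{s,t_{k-1}})\otimes A(\mathcal G,I_k)\otimes1,\\ B(\mathcal G,I)&=\bigoplus_k1\otimes B(\mathcal G,I_k)\otimes L_2(\mathcal G_{t_k,t}).\end{aligned}\tag{2.1}$$

For the rest of this section, both the noise and its reverse are predictable, and $\mathcal G$ contains $\mathcal F^{\rm lin}$.

**2.2 Lemma.** $A(\mathcal G,I)$ is orthogonal to $B(\mathcal G,I)$.

**Proof.** Split each $L_2(\mathcal F_{I_k})$ into the constants, the centered part of $L_2(\mathcal G_{I_k})$, and $N_k$. Both $A_\pi$ and $B_\pi$ are sums of tensor products of these pieces. So their projections commute, and the product is the projection onto $\bigoplus_kN_k$.

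In the strong limit, the product of the projections onto $A(\mathcal G,I)$ and $B(\mathcal G,I)$ is the projection onto $\bigcap_\pi\bigoplus_kN_k$. An element of this intersection belongs to $\hat L_1$, hence to $L_2(\mathcal F^{\rm lin}_I)$ by 1.2(c,d). It is also orthogonal to $L_2(\mathcal G_I)$, so it vanishes. ∎

We need a conditional version, which is much stronger.

**2.3 Lemma.** Given $\mathcal G_I$, any finite family of elements of $A(\mathcal G,I)\cup B(\mathcal G,I)$ is jointly centered Gaussian. Moreover, $\mathbb E(uv|\mathcal G_I)=0$ for $u\in A(\mathcal G,I)$ and $v\in B(\mathcal G,I)$.

**Proof.** For $J=(a,b)\subset I$ put
$$u_J=\mathbb E(u|\mathcal F_{s,b})-\mathbb E(u|\mathcal F_{s,a}),\qquad v_J=\mathbb E(v|\mathcal F_{a,t})-\mathbb E(v|\mathcal F_{b,t}).$$
For $J=I_k$ these are the components of $u$ and $v$ in (2.1). They are measurable with respect to $\mathcal G_I\vee\mathcal F_J$ and have zero conditional mean given $\mathcal G_I$. By predictability in both directions, $r\mapsto u_{(s,r)}$ and $r\mapsto v_{(s,r)}$ have continuous versions.

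The $\sigma$-fields of disjoint intervals are conditionally independent given $\mathcal G_I$. Therefore, under almost every conditional measure, finitely many of these processes form a continuous process with independent increments. (Check this at rational times and use continuity.) By Lévy's theorem, such a process is Gaussian, with continuous mean and covariance. This proves the first claim.

It follows also that
$$\alpha(J)=\mathbb E(u_J^2|\mathcal G_I),\quad\beta(J)=\mathbb E(v_J^2|\mathcal G_I),\quad\gamma(J)=\mathbb E(u_Jv_J|\mathcal G_I)$$
define nonatomic random measures on $I$, the last one signed. They satisfy $|\gamma|(S)^2\le\alpha(S)\beta(S)$ for all Borel sets $S$. Note that $\alpha((a,b))$ is $\mathcal F_{s,b}$-measurable, while $\beta((a,b))$ is $\mathcal F_{a,t}$-measurable.

We show that $|\gamma|\ll m$ almost surely, where $m=\mathbb E\beta$ is nonrandom. The distribution function of $\alpha$ is continuous and adapted to $(\mathcal F_{s,r})_r$. Hence $h=d\alpha/d(\alpha+m)$ has a predictable version [7, I.3.13]. Let $S=\{h=1\}\subset\Omega\times I$. For almost every $\omega$ we have $m(S_\omega)=0$, and $\alpha\ll m$ outside $S_\omega$.

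For $\Lambda\in\mathcal F_{s,a}$, independence gives
$$\mathbb E\big(1_\Lambda\,\beta((a,b])\big)=P(\Lambda)\,m((a,b]).$$
So $P(d\omega)\beta(\omega,dr)$ and $P\otimes m$ agree on all predictable sets. In particular, $\beta(S_\omega)=0$ almost surely. Thus $|\gamma|$ vanishes on $S_\omega$, and $|\gamma|\ll\alpha\ll m$ outside it. Consequently, the finite measure $P(d\omega)|\gamma|(\omega,dr)$ is absolutely continuous with respect to $P\otimes m$.

Let $g$ be bounded and $\mathcal G_I$-measurable. Given a partition, put $g_k=\mathbb E(g|\mathcal F_{I\setminus I_k})$; this is again $\mathcal G_I$-measurable. By (2.1),
$$g_ku_{I_k}\in L_2(\mathcal F_{I\setminus I_k})\otimes A(\mathcal G,I_k),\qquad v_{I_k}\in L_2(\mathcal F_{I\setminus I_k})\otimes B(\mathcal G,I_k).$$
Lemma 2.2 gives $\mathbb E(g_k\gamma(I_k))=0$, and so
$$\mathbb E(guv)=\sum_k\mathbb E\big((g-g_k)\gamma(I_k)\big).$$
The function on $\Omega\times I$ equal to $g-g_k$ on $\Omega\times I_k$ is bounded by $2\|g\|_\infty$. By 1.2(a), it tends to $0$ in $L_2(P\otimes m)$ as the mesh tends to $0$. By the absolute continuity just proved, the sum tends to $0$. Hence $\mathbb E(guv)=0$. ∎

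**2.4 Theorem.** If a noise and its reverse are predictable, then there is a subsystem $\mathcal G$ such that, for all $I$,

(a) $A(\mathcal F^{\rm lin},I)$ is orthogonal to $L_2(\mathcal G_I)$;

(b) $B(\mathcal G,I)=\{0\}$.

**Proof.** Consider the subsystems that contain $\mathcal F^{\rm lin}$ and satisfy (a). One of them is $\mathcal F^{\rm lin}$, and the join of a chain of them is again one of them. By Zorn's lemma there is a maximal one, $\mathcal G$.

Property (a) says that $A(\mathcal F^{\rm lin},I_k)\subset N_k$. Applying (2.1) to $\mathcal F^{\rm lin}$, we get $A(\mathcal F^{\rm lin},I)\subset A(\mathcal G,I)$.

Let $\mathcal G'_I$ be generated by $\mathcal G_I$ and $B(\mathcal G,I)$. By (2.1), $\mathcal G'$ is a subsystem. By Lemma 2.3, each $u\in A(\mathcal G,I)$ is conditionally independent of $B(\mathcal G,I)$ given $\mathcal G_I$. Therefore $\mathbb E(u|\mathcal G'_I)=\mathbb E(u|\mathcal G_I)=0$, and $\mathcal G'$ satisfies (a).

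By maximality, $\mathcal G'=\mathcal G$. So $B(\mathcal G,I)$ is both contained in $L_2(\mathcal G_I)$ and orthogonal to it. ∎

## 3. A cotype argument

The cotype inequality gives information in only one direction of time. We apply it to $X$ and to $X^{-1}$, and combine the two conclusions by Theorem 2.4.

**3.1 Lemma.** Let $X$ be a Brownian motion in $\mathrm{GL}(E)$. Then its noise and the reversed noise are predictable, and for every $T$
$$\sup_{0\le t\le T}\mathbb E\big(\|X_{0,t}\|^2+\|X_{0,t}^{-1}\|^2\big)<\infty.\tag{3.2}$$

**Proof.** By the uniform boundedness principle, $X_{s,t}$ and $X_{s,t}^{-1}$ are almost surely locally bounded and strongly continuous in $(s,t)$.

Let $\varphi(U)$ be a bounded continuous function of finitely many vectors $Ux_i$. Let $X'$ be an independent copy of $X$, with expectation $\mathbb E'$. For $a\le r\le b$, the conditional expectations of $\varphi(X_{a,b})$ given $\mathcal F_{a,r}$ and given $\mathcal F_{r,b}$ are
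$$\mathbb E'\varphi(X'_{r,b}X_{a,r})\quad\text{and}\quad\mathbb E'\varphi(X_{r,b}X'_{a,r}).$$
Both are continuous in $r$. Products of such variables over consecutive intervals are total in $L_2$, and their martingales are products of the above. Doob's inequality gives predictability in both directions.

The function $n(t)=\max(\|X_{0,t}\|,\|X_{0,t}^{-1}\|)$ is lower semicontinuous and locally bounded. Choose $M>1$ such that the stopping time $\tau=\inf\{t:n(t)>M\}$ is positive with positive probability. By Blumenthal's law, $\tau>0$ almost surely. By lower semicontinuity, $n\le M$ on $[0,\tau]$, endpoint included.

Path continuity gives the strong Markov property in the usual way. Restarting at $\tau$ repeatedly, we obtain independent copies $\tau_i$ of $\tau$ such that $n\le M^k$ on $[0,\tau_1+\dots+\tau_k]$. Hence, for $\lambda>0$,
$$P\Big(\sup_{t\le T}n(t)>M^k\Big)\le e^{\lambda T}\big(\mathbb Ee^{-\lambda\tau}\big)^k.$$
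Taking $\lambda$ so large that $\mathbb Ee^{-\lambda\tau}<M^{-2}$, we get (3.2). ∎

Let $D$ be a separable reflexive space. A *regular flow* in $D$ over a noise is a stationary family of $\mathcal F_{s,t}$-measurable operators $Z_{s,t}\in\mathrm{GL}(D)$ that satisfies $Z_{r,t}=Z_{s,t}Z_{r,s}$ and (3.2), and is almost surely weakly continuous in $(s,t)$. Then $Z_{-t,-s}^{-1}$ and $Z^*_{-t,-s}$ are regular flows over the reversed noise, in $D$ and $D^*$ respectively. Write $P_t=\mathbb EZ_{0,t}$.

**3.3 Lemma.** For a regular flow and every $x\in D$, $\mathbb E\|Z_{0,t}x-x\|^2\to0$ as $t\to0$.

**Proof.** By (3.2), the vectors with this property form a closed, hence weakly closed, subspace. The vectors $x_\varepsilon=\varepsilon^{-1}\int_0^\varepsilon P_sx\,ds$ converge weakly to $x$, so it suffices to treat them.

The vector $(Z_{0,t}-1)P_sx$ has the same law as $\mathbb E(Z_{0,s+t}x-Z_{0,s}x\,|\,\mathcal F_{s,s+t})$. Therefore
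$$\|Z_{0,t}x_\varepsilon-x_\varepsilon\|_{L_2(\Omega;D)}\le\frac1\varepsilon\int_0^\varepsilon\|Z_{0,s+t}x-Z_{0,s}x\|_{L_2(\Omega;D)}\,ds.$$
The map $s\mapsto Z_{0,s}x\in L_2(\Omega;D)$ is measurable and locally bounded. The right-hand side tends to $0$ by the continuity of translations in the Bochner space $L_1$. ∎

**3.4 Lemma.** Let $Z$ be a regular flow in a space $D$ of martingale cotype 2. Let $\mathcal G$ be a subsystem with $A(\mathcal G,I)=\{0\}$ for all $I$. Then each $Z_{s,t}$ is $\mathcal G_{s,t}$-measurable.

**Proof.** Shifting $\mathcal G$ if needed, we work on $(0,T)$. Fix $x\in D$. For a partition $\pi=(t_k)$ of $(0,T)$ put
$$x_r=\mathbb E(Z_{0,r}x|\mathcal G_{0,r}),\qquad z_k=Z_{t_{k-1},t_k}x_{t_{k-1}}-x_{t_k}.$$
By independence,
$$Z_{t_k,T}\,x_{t_k}=\mathbb E(Z_{0,T}x\,|\,\mathcal G_{0,t_k}\vee\mathcal F_{t_k,T}).$$
These $\sigma$-fields decrease in $k$. So the terms of
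$$Z_{0,T}x-x_T=\sum_kZ_{t_k,T}\,z_k\tag{3.5}$$
are martingale differences, taken in reverse order. Also, $Z_{t_k,T}$ is independent of $z_k$, and Jensen's inequality gives
$$\mathbb E\|Z_{t_k,T}z_k\|^2\ge\frac{\mathbb E\|z_k\|^2}{\mathbb E\|Z_{t_k,T}^{-1}\|^2}.$$
By the cotype inequality and (3.2), there is $K$, not depending on $\pi$, such that
$$\sum_k\mathbb E\|z_k\|^2\le K^2.\tag{3.6}$$

Define nonrandom seminorms on $D^*$ by
$$|y|_k^2=\mathbb E\langle z_k,y\rangle^2,\qquad|y|_\pi^2=\sum_k|y|_k^2\le K^2\|y\|^2.$$
Put $\varepsilon_y(\delta)=\sup_{r\le\delta}(\mathbb E\|Z^*_{0,r}y-y\|^2)^{1/2}$. Lemma 3.3, applied to the adjoint flow, shows that $\varepsilon_y(\delta)\to0$ as $\delta\to0$.

We claim that $|y|_\pi\to0$ along the net of partitions. Fix a partition $\sigma$ of mesh $\delta$, and let $\pi$ refine it. For a point $q$ of $\sigma$, the projection of $\langle Z_{0,q}x,y\rangle$ onto $A_{\pi\cap[0,q]}$ is the orthogonal sum
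$$\sum_{t_k\le q}\langle z_k,P^*_{q-t_k}y\rangle.$$
Indeed, its $k$-th term is the conditional expectation given $\mathcal G_{0,t_{k-1}}\vee\mathcal F_{I_k}$ minus that given $\mathcal G_{0,t_k}$. Since $A(\mathcal G,(0,q))=\{0\}$, we get
$$\sum_{t_k\le q}|P^*_{q-t_k}y|_k^2\to0.$$
Let $q(k)$ be the least point of $\sigma$ with $q(k)\ge t_k$. Then $\|P^*_{q(k)-t_k}y-y\|\le\varepsilon_y(\delta)$. By (3.6), $\limsup_\pi|y|_\pi\le K\varepsilon_y(\delta)$, and the claim follows. Approximating by simple functions, we deduce that $\mathbb E|\xi|_\pi^2\to0$ for every square integrable random vector $\xi$ in $D^*$.

Now take $\xi_r=Z^*_{0,T-r}y$. By (3.5), independence and stationarity,
$$\mathbb E\langle Z_{0,T}x-x_T,y\rangle^2=\sum_k\mathbb E|\xi_{t_k}|_k^2.$$
For $a\le b$ we have $Z^*_{0,b}y-Z^*_{0,a}y=Z^*_{0,a}(Z^*_{a,b}y-y)$. Hence $\|\xi_r-\xi_{r'}\|_{L_2}\le K'\varepsilon_y(|r-r'|)$ for a constant $K'$. Replacing $\xi_{t_k}$ with $\xi_{q(k)}$ and using (3.6), we obtain
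$$\big(\mathbb E\langle Z_{0,T}x-x_T,y\rangle^2\big)^{1/2}\le\Big(\sum_{q\in\sigma}\mathbb E|\xi_q|_\pi^2\Big)^{1/2}+KK'\varepsilon_y(\delta).$$
Refine $\pi$, and then let $\delta\to0$. Since $y$ is arbitrary, $Z_{0,T}x=x_T$, which is $\mathcal G_{0,T}$-measurable. ∎

**Proof of Theorem 1.3.** If $E$ has martingale cotype 2, put $D=E$ and $Z_{s,t}=X_{s,t}$. Otherwise put $D=E^*$ and $Z_{s,t}=(X_{s,t}^{-1})^*$. By Lemma 3.1, $Z$ is a regular flow in a space of martingale cotype 2. Inversion and taking adjoints are Borel operations, so $X_{s,t}$, $Z_{s,t}$ and $Z_{s,t}^{-1}$ generate the same $\sigma$-field.

Take $\mathcal G$ from Theorem 2.4. By 2.4(b), Lemma 3.4 applies to the flow $Z^{-1}_{-t,-s}$ over the reversed noise. It gives $\mathcal G=\mathcal F$. Now 2.4(a) says that $A(\mathcal F^{\rm lin},I)=\{0\}$ for all $I$. Lemma 3.4, applied to $Z$ and $\mathcal F^{\rm lin}$, gives $\mathcal F^{\rm lin}=\mathcal F$. ∎

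## 4. Black noises on the circle

Let $G$ be the Polish group of increasing homeomorphisms of $\mathbb R$ that commute with $x\mapsto x+1$, with the uniform topology. Consider Itô equations
$$dY=\sigma(Y)\,dW+b(Y)\,dt,$$
where $W$ is a standard scalar Brownian motion, and $\sigma>0$ and $b$ are smooth and 1-periodic. The flow of such an equation is a Brownian motion in $G$ [9, Chap. 4]. Its noise is that of $W$, since $W$ can be recovered from any one trajectory.

Let $\mathcal S$ be the set of laws of these flows. Let $\mathcal B$ be its closure in the Polish space of probability measures on $C([0,\infty),G)$. Independence and stationarity of increments survive weak limits, so every element of $\mathcal B$ is the law of a Brownian motion. We shall see that a generic element is black.

**4.1 Lemma.** Let $f$ be a bounded continuous function of finitely many increments of $X$. For every finite union $A$ of bounded intervals, $\|\mathbb E(f|\mathcal F_A)\|^2$ is continuous on $\mathcal B$. The function $\|Qf\|^2$ is upper semicontinuous on $\mathcal B$.

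**Proof.** Take a partition containing all the endpoints involved. Then $\|\mathbb E(f|\mathcal F_A)\|^2=\mathbb E(ff')$, where $f'$ uses the same increments on the cells inside $A$ and independent copies on the others. This is the integral of a bounded continuous function against a finite product of laws of increments, so it is continuous.

Divide an interval carrying $f$ into $2^m$ equal cells $I_k$. By 1.2(b),
$$\sum_k\operatorname{Var}\mathbb E(f|\mathcal F_{I_k})=\mu_f\{C\ne\emptyset,\ C\subset I_k\text{ for some }k\}.$$
These continuous functions decrease to $\|Qf\|^2$ as $m\to\infty$. ∎

Fix $c>0$, a smooth 1-periodic $b$, and a smooth 1-periodic $a>0$ with $\int_0^1a^{-2}=1$. For a continuous path $z$ with $z(0)=0$, let $\Psi(z)$ be the flow of
$$Y_t=x+cz(t)+\int_0^tb(Y_r)\,dr.$$
By Gronwall's lemma, $\Psi$ is a continuous map into $C([0,\infty),G)$, and $\Psi(z)(t)$ is Lipschitz in $x$ with constant $e^{t\|b'\|_\infty}$.

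For a positive integer $N$, let $X^N$ be the flow of
$$dY=c\,a(NY)\,dW+b(Y)\,dt.$$
Its law belongs to $\mathcal S$. Let $Y^0$ be its trajectory from $0$, and put $M^N(t)=\int_0^ta(NY^0)\,dW$.

The next lemma expresses two effects. The fast phases $NY$ of different trajectories synchronize under a common driving motion. Under weakly correlated driving motions they are almost independent.

**4.2 Lemma.** (a) For every $T$,
$$\sup_{t\le T,\,x\in\mathbb R}|X^N(t)x-\Psi(M^N)(t)x|\to0\quad\text{in probability.}$$

(b) Let $W,\tilde W$ be standard Brownian motions with correlation $\rho\in[0,1)$, and construct $\tilde M^N$ from $\tilde W$. Then $(M^N,\tilde M^N)$ converges in law to a pair of standard Brownian motions with correlation $\rho\kappa(\rho)$, where $\kappa(\rho)>0$ and
$$\kappa(\rho)\to\Big(\int_0^1a^{-1}\Big)^2\quad\text{as }\rho\to0.$$

**Proof.** (a) Let $Y$ be the trajectory from $x$, and put $\Delta=a(NY)-a(NY^0)$. Given a small $\varepsilon$, take a smooth 1-periodic $\chi$ with $0\le\chi\le1/\varepsilon$ and $\int_0^1\chi=1$, supported within $\varepsilon$ of the integers. There is a smooth periodic $\psi$ with $\psi''=1-\chi$. Itô's formula for $N^{-2}\psi(N(Y-Y^0))$ gives, for fixed $\varepsilon$,
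$$\mathbb E\int_0^T\big(1-\chi(N(Y-Y^0))\big)\Delta^2\,dt=O(1/N).$$
Whenever $\chi(N(Y-Y^0))\ne0$, we have $|\Delta|\le\varepsilon\|a'\|_\infty$. Hence
$$\limsup_N\mathbb E\int_0^T\Delta^2\,dt\le\varepsilon T\|a'\|_\infty^2.$$
Since $\varepsilon$ is arbitrary, the limit is $0$. Now
$$Y_t=x+cM^N(t)+\int_0^tb(Y_r)\,dr+c\int_0^t\Delta\,dW.$$
The inequalities of Doob and Gronwall give the convergence for each fixed $x$, uniformly in $t\le T$. Both maps in (a) are increasing and commute with integer shifts. So the supremum over $x$ exceeds the maximum over $0,\frac1m,\dots,1$ by at most $e^{T\|b'\|_\infty}/m$. This proves (a).

(b) On the two-dimensional torus consider the elliptic operator
$$L_\rho=\tfrac12a(\theta_1)^2\partial_1^2+\rho\,a(\theta_1)a(\theta_2)\,\partial_1\partial_2+\tfrac12a(\theta_2)^2\partial_2^2.$$
It has a unique invariant probability measure $\nu_\rho$, and both marginals of $\nu_\rho$ have density $a^{-2}$. For every smooth $F$, the equation $L_\rho w=F-\int F\,d\nu_\rho$ has a smooth solution. Itô's formula for $N^{-2}w(NY^0,N\tilde Y^0)$ gives
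$$\int_0^tF(NY^0,N\tilde Y^0)\,dr=t\int F\,d\nu_\rho+O(1/N)\quad\text{in }L_2.$$
Thus $\langle M^N\rangle_t\to t$, $\langle\tilde M^N\rangle_t\to t$, and $\langle M^N,\tilde M^N\rangle_t\to\rho\kappa(\rho)t$, where
$$\kappa(\rho)=\int a(\theta_1)a(\theta_2)\,d\nu_\rho.$$
The martingale central limit theorem [5, Th. 7.1.4] gives the convergence in law.

Every limit point of $\nu_\rho$ as $\rho\to0$ is invariant for $L_0$, so it is the product measure with density $a(\theta_1)^{-2}a(\theta_2)^{-2}$. This gives the limit of $\kappa$. ∎

**4.3 Lemma.** For every bounded continuous $\varphi:G\to\mathbb R$ and all $t,\varepsilon>0$, the laws with $\|Q\varphi(X(t))\|^2<\varepsilon$ form a dense open subset of $\mathcal B$.

**Proof.** The set is open by Lemma 4.1. It remains to approximate a given law in $\mathcal S$.

Conjugation by a smooth diffeomorphism $h\in G$ preserves $\mathcal S$, weak convergence and the noise; it only changes $\varphi$. Taking $h'=c/\sigma$ with $c^{-1}=\int_0^1\sigma^{-1}$, we may assume that $\sigma\equiv c$. The given law is then that of $\Psi(W)$.

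Choose $a$ with $\int_0^1a^{-2}=1$ and
$$\Big(\int_0^1a^{-1}\Big)^2\|\varphi\|_\infty^2<\varepsilon.$$
This is possible by concentrating $a^{-1}$ near one point. By Lemma 4.2, the laws of $X^N$ converge to the given law.

Let $f_N=\varphi(X^N(t))$, and let $\tilde f_N$ be the same functional of $\tilde W$. For any square integrable Wiener functional, the covariance of its values on two $\rho$-correlated Brownian motions is $\sum_{n\ge1}\rho^n\|f^{(n)}\|^2$, where $f^{(n)}$ are its chaos components. Applying this first to $f_N$, and then to the limiting functional given by Lemma 4.2, we get
$$\rho\limsup_N\|Qf_N\|^2\le\lim_N\operatorname{Cov}(f_N,\tilde f_N)\le\rho\kappa(\rho)\|\varphi\|_\infty^2.$$
Divide by $\rho$ and let $\rho\to0$. It follows that $\|Qf_N\|^2<\varepsilon$ for all large $N$. ∎

**Proof of Theorem 1.5.** Take a countable multiplicative family $\mathcal D$ of bounded continuous functions on $G$ that contains $1$ and generates the Borel $\sigma$-field. It is total in $L_2$ of every Borel probability measure on $G$. Put $f_0=\arctan(X(1)0)$.

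Let $\mathcal B_0$ consist of the laws such that $\operatorname{Var}f_0>0$ and $Q\varphi(X(t))=0$ for all $\varphi\in\mathcal D$ and all rational $t>0$. The first condition is open and holds on $\mathcal S$. By Lemma 4.3 and Baire's theorem, $\mathcal B_0$ is a dense $G_\delta$.

Products $\prod_kg_k$, where $g_k=\varphi_k(X_{t_{k-1},t_k})$ with $\varphi_k\in\mathcal D$ and rational $t_k$, are total in $L_2$. For a law in $\mathcal B_0$,
$$Q\prod_kg_k=\sum_kQg_k\prod_{l\ne k}\mathbb Eg_l=0.$$
So $\hat L_1=\{0\}$, and the noise is black by 1.2(d,e).

We turn to nonisomorphism. On $L_2(\mathcal F_{0,1})$ let $U_{m,\rho}$ be the average of the operators $\mathbb E(\cdot|\mathcal F_A)$, where $A$ includes each dyadic interval of length $2^{-m}$ independently with probability $\rho$. These operators are preserved by isomorphisms of noises. They satisfy $0\le U_{m,\rho}\le1$ and
$$\langle U_{m,\rho}f,f\rangle=\int\rho^{n_m(C)}\,\mu_f(dC),$$
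where $n_m(C)$ counts the dyadic intervals that meet $C$.

Enumerate as $f_1,f_2,\dots$ the above products for dyadic partitions of $[0,1]$. Let $R_j$ be the set of pairs $(\lambda,\lambda')\in\mathcal B^2$ such that, for some $m$ and some $\rho\in(0,1)$,
$$\begin{aligned}&\langle(1-U_{m,\rho})f_i,f_i\rangle<1/j\quad(i=1,\dots,j)&&\text{under }\lambda,\\&\langle U_{m,\rho}f_0,f_0\rangle-(\mathbb Ef_0)^2<\tfrac12\operatorname{Var}f_0&&\text{under }\lambda'.\end{aligned}$$
By Lemma 4.1, $R_j$ is open.

The set $R_j$ contains $\mathcal S\times\mathcal B_0$. Indeed, spectral sets are finite under $\lambda\in\mathcal S$, so a single $\rho$ close to $1$ gives the first line for all $m$. Nonempty spectral sets are infinite under $\lambda'\in\mathcal B_0$, so a large $m$ then gives the second line. Thus $R_j$ is dense.

For a pair in $\bigcap_jR_j$, some sequence $U_{m_j,\rho_j}$ converges strongly to $1$ under $\lambda$ but not under $\lambda'$. So the two noises are not isomorphic.

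The space $\mathcal B$ has no isolated points, since $\mathcal S$ and $\mathcal B_0$ are disjoint and dense. By the Mycielski–Kuratowski theorem [8, 19.1], a comeager relation on a nonempty perfect Polish space contains all pairs of distinct points of some Cantor set. Applying this to $\mathcal B_0^2\cap\bigcap_jR_j$, we get a continuum of nonisomorphic black noises.

Finally, project $G$ onto the group of orientation preserving homeomorphisms of $\mathbb R/\mathbb Z$. The path $r\mapsto X_{s,r}$ is the unique continuous lift of its projection that starts at the identity. Hence the projected motion generates the same noise. ∎

**Proof of Corollary 1.6.** A continuous injective homomorphism of Polish groups preserves the noise of a Brownian motion. Identify $\mathbb R$ with $(0,1)$ by an increasing homeomorphism, so that $G$ acts on $[0,1]$ fixing the endpoints. Let it act on the radius of a closed coordinate ball in the manifold, and trivially outside the ball. This gives such a homomorphism into the homeomorphism group. The isometry group of the Urysohn space contains a copy of every Polish group [18]. ∎

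## 5. The reflexive case

Now let $X$ be a Brownian motion in an arbitrary Polish group $G$, with unit $e$ and a complete compatible metric $d$. We find a subgroup with a finer topology that still carries the paths of $X$ and has a faithful reflexive representation.

A *length* is a function $p\ge0$ on $G$ with $p(e)=0$, $p(g^{-1})=p(g)$ and $p(gh)\le p(g)+p(h)$. A compatible left-invariant metric gives a continuous length $q$ such that $q(g_i)\to0$ if and only if $g_i\to e$.

The law of $X$ on $C([0,n],G)$ is tight for each $n$. By the Borel–Cantelli lemma, there are symmetric compact sets $K_1\subset K_2\subset\cdots$, containing $e$, such that almost surely each set $X([0,T])$ lies in some $K_n$.

**5.1 Lemma.** For every $n$ there is a continuous length $p_n$ such that $p_n\le2^{-n}$ on $K_n$, and $\{p_n\le n\}$ lies within $d$-distance $1/n$ of a compact set.

**Proof.** Given $M>0$, assign to $g$ the cost $\min(Mq(g),2^{-n})$ if $g\in K_n$, and $Mq(g)$ otherwise. Let $p_n(g)$ be the infimum of the total cost over all finite factorizations of $g$. This is a length. It is continuous because $p_n\le Mq$, and it is at most $2^{-n}$ on $K_n$.

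Let $p_n(g)\le n$, and put $r=(n+1)2^n$. Take a factorization of cost less than $n+1$, and merge adjacent factors charged by $Mq$. We get
$$g=u_0k_1u_1\cdots k_ru_r,\qquad k_i\in K_n,\quad q(u_i)\le(n+1)/M.$$
By compactness of $K_n$ and continuity of multiplication, for large $M$ all such products are within $1/n$ of the compact set $K_n^r$. ∎

Put
$$\ell=q+\sum_np_n,\qquad\Gamma=\{\ell<\infty\}.$$
Then $\Gamma$ is a Borel subgroup containing every $K_n$. Each set $\{\ell\le R\}$ is closed, and totally bounded by Lemma 5.1, hence compact in $G$.

If $g,h,u_i\in\Gamma$ and $u_i\to e$ in $G$, then
$$\ell(gu_ih)-\ell(u_i)\to\ell(gh).\tag{5.2}$$
This is dominated convergence: $p_n(gu_ih)-p_n(u_i)$ tends to $p_n(gh)$, and its modulus is at most $p_n(g)+p_n(h)$.

Equip $\Gamma$ with the left-invariant metric $\ell(g^{-1}h)$. By (5.2) with $h=g^{-1}$, conjugations are continuous, so $\Gamma$ is a topological group. By (5.2) with $h=e$, we have $g_i\to g$ in $\Gamma$ if and only if $g_i\to g$ in $G$ and $\ell(g_i)\to\ell(g)$.

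So $\Gamma$ is homeomorphic to the graph of $\ell$ in $G\times\mathbb R$. It is therefore separable, and its Borel sets are those inherited from $G$. On each $K_n$ the series for $\ell$ converges uniformly, so the two topologies agree there. Hence $X$ is a Brownian motion in $\Gamma$.

**5.3 Lemma.** The function $F=\exp(-\ell)$ on $\Gamma$ satisfies
$$\lim_i\lim_jF(g_ih_j)=\lim_j\lim_iF(g_ih_j)$$
whenever both iterated limits exist.

**Proof.** Pass to subsequences so that $\ell(g_i)\to a$ and $\ell(h_j)\to b$ in $[0,\infty]$. If $a$ or $b$ is infinite, then both iterated limits vanish, since $\ell(g_ih_j)\ge|\ell(g_i)-\ell(h_j)|$.

Otherwise, by compactness, we may assume that $g_i\to g$ and $h_j\to h$ in $G$, with $g,h\in\Gamma$. By (5.2),
$$\ell(g^{-1}g_i)\to a-\ell(g),\qquad\ell(h^{-1}h_j)\to b-\ell(h).$$
Write $g_ih_j=g\,(g^{-1}g_i)\,h\,(h^{-1}h_j)$ and apply (5.2) twice. In either order, the iterated limit of $\ell(g_ih_j)$ is $\ell(gh)+a-\ell(g)+b-\ell(h)$. ∎

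**Proof of Theorem 1.7.** By Grothendieck's double limit criterion [6] and Lemma 5.3, the bounded continuous function $F$ is weakly almost periodic on $\Gamma$. Every continuous weakly almost periodic function on a topological group is a matrix coefficient of a strongly continuous representation by linear isometries of a reflexive space (Megrelishvili [11]; see also Shtern [13]). Thus
$$F(g)=\langle\pi(g)\xi,\eta\rangle$$
for such a representation $\pi$.

Restrict $\pi$ to the closed span $E$ of the orbit of $\xi$. This space is separable and reflexive. If $\pi(g)=1$ on $E$, then $F(g)=F(e)=1$, so $g=e$. Hence $\pi$ is injective and continuous, and $\pi(X)$ is a Brownian motion in the isometry group of $E$. By the Lusin–Souslin theorem, it generates the same noise as $X$. ∎
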